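\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\LC}{\mathsf{LC}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Maximal Volume Entropy Rigidity\\ under the Measure Contraction Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

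\begin{abstract}
The measure contraction property $\MCP(-(N-1),N)$ bounds the volume entropy by $N-1$. We classify the equality case among normal covers of compact $\RCD$ spaces, whatever the constants in the $\RCD$ condition. Equality forces the space to be smooth and symmetric of rank one, and the real, complex, quaternionic and Cayley hyperbolic spaces all occur. For closed manifolds it suffices that distance functions satisfy $\Delta r\le h+c/r$ for large $r$, where $h>0$ is the entropy and $c<1$. This threshold is optimal. As an application we prove an almost rigidity theorem, which includes K\"ahler manifolds with a lower bound on the bisectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a connected normal covering space of a compact metric measure space $(X,d,m)$, with the lifted distance and measure. Its volume entropy is
\[
h(Y)=\lim_{R\to\infty}\frac1R\ln m(B_Y(x,R)).
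\]
When $Y$ is the universal cover we also write $h(X)$.

Ledrappier and Wang \cite{LW} proved that a closed $n$-manifold with $\Ric\ge-(n-1)$ and entropy $n-1$ is hyperbolic; see also Liu \cite{Liu}. They proved analogous theorems for K\"ahler manifolds with bisectional curvature bounded below and for quaternionic K\"ahler manifolds. The real case was extended to Alexandrov spaces by Jiang \cite{Ji}, and to $\RCD^*(-(N-1),N)$ spaces by Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei \cite{CDNPSW}. Quantitative versions of the real case are due to Chen, Rong and Xu \cite{CRX} and to Chen and Xu \cite{CX}.

These proofs have two steps. A Laplacian comparison produces a Busemann function with constant Laplacian. A sharp curvature inequality, tailored to the model space, then determines its Hessian. The first step needs only the measure contraction property of Ohta and Sturm \cite{Oh,St}, and it is noted in \cite[\S3.1]{CDNPSW} that $\MCP(-(N-1),N)$ implies $h\le N-1$. The second step has no counterpart under $\MCP$, a condition for which the splitting and maximal diameter theorems fail \cite{KR}.

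In fact $\MCP$ has more extremal spaces than the real hyperbolic ones. Let $\mathbb{KH}$ be a rank one symmetric space of noncompact type and real dimension $n$. Put $q=0,1,3,7$ in the real, complex, quaternionic and Cayley cases, and let $-\kappa^2$ be the largest sectional curvature. Then
\begin{equation}\label{eq-model}
\Delta r=\kappa\big((n-1)\coth\kappa r+q\tanh\kappa r\big),\qquad h=(n-1+q)\kappa .
\end{equation}
For $\kappa=1$ and $N=n+q$ this gives $\Delta r\le(N-1)\coth r$ and $h=N-1$. So $\mathbb{KH}$ is extremal for $\MCP(-(N-1),N)$, although it violates $\Ric\ge-(N-1)$ if $q>0$. We show that there are no further examples.

By an \emph{$\RCD$ space} we mean an $\RCD(K,N_0)$ space for some $K\in\RR$ and $N_0<\infty$. These constants are unrelated to $N$. Every closed Riemannian manifold is an $\RCD$ space, and so is every compact finite-dimensional Alexandrov space.

\begin{thm}\label{thm-MCP}
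Let $Y$ be a normal cover of a compact $\RCD$ space, and suppose that $Y$ satisfies $\MCP(-(N-1),N)$ with $1<N<\infty$. Then $h(Y)\le N-1$. Equality holds if and only if $Y$ is a rank one symmetric space with $n+q\le N$, scaled to have entropy $N-1$, and $m$ is a constant multiple of its volume. All these spaces occur.
\end{thm}

This contains the main theorem of \cite{CDNPSW}; see Remark \ref{rmk-recover}. The compact quotient cannot be replaced by a cocompact isometry group, because the nonsymmetric Damek--Ricci spaces \cite{DR} also satisfy \eqref{eq-model}.

Only the behaviour of the comparison at large distances matters. Write $r_x=d(x,\cdot)$. Let $a>0$, and let $\eps:(0,\infty)\to[0,\infty)$ be continuous and nonincreasing, with limit $0$ at infinity. We say that $Y$ satisfies $\LC(a,\eps)$ if
\[
\bD r_x\le\big(a+\eps(r_x)\big)\,m\quad\text{on }Y\setminus\{x\},\quad\text{for every }x\in Y.
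\]
We put $I(T)=\exp\int_1^T\eps(r)\,dr$.

\begin{thm}\label{thm-LC}
Let $Y$ be a normal cover of a compact $\RCD$ space $X$, and suppose that $Y$ satisfies $\LC(a,\eps)$. Then $h(Y)\le a$. Assume in addition one of the following.
\begin{itemize}
\item[(i)] $\int_1^\infty\eps<\infty$.
\item[(ii)] $X$ is a closed Riemannian manifold with a smooth positive measure, and $\liminf_{T\to\infty}I(T)/T=0$.
\end{itemize}
Then $h(Y)=a$ if and only if $Y$ is a rank one symmetric space of entropy $a$ and $m$ is a constant multiple of its volume.
\end{thm}

The condition on $I$ in (ii) holds if $\eps(r)\le c/r$ for large $r$, with $c<1$. It cannot be relaxed to boundedness of $I(T)/T$. Indeed, $\mathbb H^2\times\RR$ covers closed manifolds, has entropy $1$, and satisfies $\Delta r\le\coth r+1/r$.

The closest results without a sharp curvature bound are those of Knieper \cite{Kn}, Zimmer \cite{Zi}, and Ledrappier and Shu \cite{LS}. They concern smooth manifolds without conjugate points. Here both smoothness and the absence of conjugate points are conclusions. Smoothness is the main step, and it needs no discrete group.

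\begin{thm}\label{thm-smooth}
Let $(Y,d,m)$ be an $\RCD$ space with a cocompact group of measure preserving isometries. Suppose that $Y$ satisfies $\LC(a,\eps)$ with $\int_1^\infty\eps<\infty$, and that $h(Y)=a$. Then $(Y,d)$ is a smooth Riemannian manifold of dimension at least two, and $m=e^{-\phi}\vol$ for a smooth function $\phi$.
\end{thm}

The bottom $\lambda_0(Y)$ of the spectrum is at most $h(Y)^2/4$, with equality for symmetric spaces. Thus Theorem \ref{thm-LC} has the following consequence.

\begin{cor}
Under the assumptions of Theorem \ref{thm-LC}, with (i) or (ii), we have $\lambda_0(Y)\le a^2/4$. Equality holds if and only if $Y$ is a rank one symmetric space of entropy $a$, up to a scaling of the measure.
\end{cor}

Since singular limit spaces are allowed in Theorem \ref{thm-smooth}, we also obtain almost rigidity. No systole bound is needed.

\begin{thm}\label{thm-stab}
Given $n\ge2$, $K<0$, $N>1$ and $D,v,\delta>0$, there is $\eta>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold whose universal cover satisfies $\MCP(-(N-1),N)$, with
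\[
\Ric\ge K,\qquad \diam M\le D,\qquad h(M)\ge N-1-\eta .
\]
Assume either that unit balls in $\tilde M$ have volume at least $v$, or that $(N-1)^2>-K(n-2)$. Then $M$ is diffeomorphic and $\delta$-Gromov--Hausdorff close to a compact quotient of one of the spaces in Theorem \ref{thm-MCP}.
\end{thm}

For $N=n$ and $K=-(n-1)$ this is the almost rigidity theorem of \cite{CRX}. Another case is a quantitative form of the K\"ahler theorem of \cite{LW}. Bisectional curvature is normalized as in that paper, so that the model has holomorphic sectional curvature $-4$.

\begin{cor}\label{cor-Kahler}
Given $k\ge2$ and $D,\delta>0$, there is $\eta>0$ with the following property. A closed K\"ahler manifold of complex dimension $k$, with bisectional curvature at least $-2$, diameter at most $D$ and entropy at least $2k-\eta$, is biholomorphic and $\delta$-Gromov--Hausdorff close to a complex hyperbolic manifold.
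\end{cor}

We do not treat $\MCP$ spaces that fail the $\RCD$ condition for all constants, such as non-Riemannian Finsler manifolds. We also do not know whether case (ii) of Theorem \ref{thm-LC} extends to singular spaces.

The strategy is as follows. One Busemann function no longer determines the geometry, so we use all the Busemann functions with Laplacian $a$. They exist by the argument of Ledrappier and Wang. Integrability of $\eps$ shows that their gradient lines through any given point fill a set of positive measure. The $\RCD$ condition, with its non-sharp constant, shows that these lines depend in a Lipschitz way on their initial directions. So the directions fill a set of positive measure in a sphere of full dimension. The Busemann functions therefore give coordinates, and the equations $|\nabla b|=1$ determine the metric. Together with $\Delta b=a$, this starts an elliptic bootstrap. A bootstrap of this kind, with eigenfunctions in place of Busemann functions, was used by Huang \cite{Hu}.

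Once the space is smooth, the gradient lines form a hyperbolic attractor of the geodesic flow. Here we use the relation between volume growth and Jacobi tensors exploited in \cite{Kn,Zi}. Since the flow preserves volume, the attractor is the whole unit tangent bundle. The final identification of the space is the theorem of Foulon--Labourie, Benoist--Foulon--Labourie and Besson--Courtois--Gallot.

Section \ref{sec-prelim} states the results we quote. Section \ref{sec-Busemann} constructs the Busemann functions and their flows. Theorem \ref{thm-smooth} is proved in Section \ref{sec-smooth}. Section \ref{sec-flow} studies the geodesic flow, and Section \ref{sec-proofs} contains the remaining proofs.

\section{Preliminaries}\label{sec-prelim}

Let $(Y,d,m)$ be an $\RCD(K,N_0)$ space with $\supp m=Y$. We may assume $K\le0$, and we put $L=\sqrt{-K}$. Covering spaces of $\RCD(K,N_0)$ spaces are again $\RCD(K,N_0)$ spaces \cite{MW}.

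\subsection{Calculus on $\RCD$ spaces}
We use the calculus of \cite{Gi}, localized with cut-off functions as in \cite[\S2]{CDNPSW}. The measure valued Laplacian is denoted by $\bD$. For a Lipschitz function, $|\nabla f|$ equals the local Lipschitz constant a.e.\ \cite{Ch}. Conversely, a locally Sobolev function with $|\nabla f|\le C$ has a $C$-Lipschitz representative. A continuous subharmonic function that attains its maximum is constant \cite{GR}.

Locally Lipschitz functions $f,f'$ with constant Laplacian are locally test functions. By \cite[\S3.3]{Gi} they satisfy
\begin{gather}
\tfrac12\bD|\nabla f|^2\ge\big(|\Hess f|_{HS}^2+K|\nabla f|^2\big)\,m,\label{eq-Bochner}\\
d\ip{\nabla f}{\nabla f'}=\Hess f(\nabla f',\cdot)+\Hess f'(\nabla f,\cdot).\label{eq-product}
\end{gather}

\subsection{Structure theory}
Geodesics in $Y$ do not branch \cite{De}. There is an integer $n$, the essential dimension, such that the tangent module has dimension $n$ and $m\ll\mathcal H^n$; see \cite{BS} and the references there. The essential dimension is lower semicontinuous under pointed measured Gromov--Hausdorff convergence \cite{Ki}.

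The next statement combines the stability of the Laplacian \cite[Theorem 4.4]{AH} with the functional splitting theorem \cite[Lemma 1.21]{ABS}.

\begin{lem}\label{lem-split}
Let $(Y_j,y_j)$ be $\RCD(K_j,N_0)$ spaces converging to $Z$, with $K_j\to0$. Let $u_j:Y_j\to\RR^k$ be uniformly Lipschitz, with $u_j(y_j)=0$. Suppose that, uniformly on balls of fixed radius about $y_j$, the Laplacians of $u_j$ tend to $0$ and the Gram matrices of their gradients tend to the identity. Then $Z=\RR^k\times Z'$, and a subsequence of $u_j$ converges locally uniformly to the projection onto $\RR^k$.
\end{lem}

\subsection{The Laplacian of distance functions}
Fix $x\in Y$. By Cavalletti and Mondino \cite[Theorem 1.1, Corollary 4.19]{CM}, there is a disintegration
\[
m=\int(\gamma_\alpha)_\sharp\big(J_\alpha(t)\,dt\big)\,d\mathfrak q(\alpha)
\]
along disjoint unit speed minimizing geodesics $\gamma_\alpha:(0,\ell_\alpha)\to Y$ issuing from $x$. Each $J_\alpha$ is positive and locally Lipschitz. The absolutely continuous part of $\bD r_x$ has density $(\ln J_\alpha)'$, and the singular part is nonpositive. So $\LC(a,\eps)$ implies, for almost every $\alpha$,
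\begin{equation}\label{eq-needle}
(\ln J_\alpha)'\le a+\eps .
\end{equation}

If $Y$ satisfies $\MCP(-(N-1),N)$, then $\bD r_x\le(N-1)\coth(r_x)\,m$ by \cite{CM}. On a Riemannian manifold this inequality is equivalent to $\MCP(-(N-1),N)$, as one sees by integrating along geodesics. The measure contraction property passes to pointed measured Gromov--Hausdorff limits \cite[\S6]{Oh}.

\subsection{Regular Lagrangian Flows}
We use the existence and uniqueness theorem of Ambrosio and Trevisan \cite{AT}, and the Lipschitz estimate of Han \cite{Ha}.

\begin{thm}\label{thm-RLF}
Let $V$ be a compactly supported Sobolev vector field with $|V|\le1$, bounded divergence, and $|\nabla V|\le L'$. Its Regular Lagrangian Flow is represented by a continuous one-parameter group of homeomorphisms $F_t$ such that
\[
\operatorname{Lip}(F_t)\le e^{L'|t|},\qquad d(F_ty,y)\le|t|,\qquad (F_t)_\sharp m\le e^{C|t|}m .
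\]
For Lipschitz $f$ and almost every $y$ we have $f(F_ty)-f(y)=\int_0^t\ip{\nabla f}{V}(F_sy)\,ds$.
\end{thm}

If $\ip{\nabla f}{V}$ has a continuous representative, the last identity holds for every $y$, by continuity.

\subsection{Asymptotically harmonic manifolds}
The following theorem combines \cite{FL}, \cite{BFL} and \cite{BCG}. It is stated in this form in \cite[Theorem 3.6]{Kn}.

\begin{thm}\label{thm-AH}
A closed Riemannian manifold with Anosov geodesic flow, all of whose horospheres have the same constant mean curvature, is locally symmetric of negative curvature.
\end{thm}

\section{Construction of Busemann functions}\label{sec-Busemann}

In Sections \ref{sec-Busemann}--\ref{sec-flow}, $Y$ is an $\RCD(K,N_0)$ space satisfying $\LC(a,\eps)$, and $G$ is a cocompact group of measure preserving isometries. We fix $D$ such that every point lies within distance $D$ of every orbit.

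\subsection{Volume growth estimates}
Put $V(R)=\sup_xm(B(x,R))$ and $v_1=\inf_xm(B(x,1))>0$. For every $o\in Y$,
\[
V(R)\le m(B(o,R+D))\le V(R+D).
\]

\begin{lem}\label{lem-Fekete}
We have $h(Y)=\inf_{R>0}\frac1R\ln\big(V(R+3)/v_1\big)$.
\end{lem}

\begin{proof}
A maximal $2$-separated subset of $B(x,R)$ has at most $V(R+1)/v_1$ points. The balls of radius $S+2$ about these points cover $B(x,R+S)$. So $V(R+S)\le V(R+1)V(S+2)/v_1$. It follows that $R\mapsto V(R+3)/v_1$ is submultiplicative, and Fekete's lemma applies.
\end{proof}

Let $A_x=\{1\le r_x\le2\}$.

\begin{lem}\label{lem-shadow}
Let $B\subset\{r_x\ge2\}$ and $W\subset A_x$ be Borel sets. Suppose that $W$ contains every point of $A_x$ lying on a minimizing geodesic from $x$ to a point of $B$. Then, for $s>a$,
\[
\int_Be^{-sr_x}\,dm\le m(W)\int_2^\infty I(t)\,e^{(a-s)t}\,dt<\infty .
\]
In particular $h(Y)\le a$.
\end{lem}

\begin{proof}
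By \eqref{eq-needle}, $J_\alpha(t)\le I(t)e^{at}\int_1^2J_\alpha$ for $2\le t<\ell_\alpha$. If $\gamma_\alpha$ meets $B$, then $\gamma_\alpha([1,2])\subset W$. Integrating in $t$ and $\alpha$ gives the inequality. The right side is finite because $\eps\to0$. For the last assertion take $B=\{r_x\ge2\}$ and $W=A_x$.
\end{proof}

From now until the end of Section \ref{sec-flow} we assume that $h(Y)=a$. Fix $o\in Y$, and let $Z_s=\int e^{-sr_o}\,dm$ for $s>a$. Lemma \ref{lem-Fekete} gives $m(B(o,R))\ge c\,e^{aR}$ for large $R$. Hence there is $c_0>0$ such that
\begin{equation}\label{eq-Z}
Z_s\ge\frac{c_0}{s-a}\qquad(a<s<a+1).
\end{equation}

\subsection{Busemann functions with constant Laplacian}
Identify $z\in Y$ with the function $r_z-r_z(o)$, and let $\hat Y$ be the closure of $Y$ under locally uniform convergence. This space is compact and metrizable, and $Y$ is open in it.

Every $\xi\in\hat Y\setminus Y$ is $1$-Lipschitz and decreases at unit rate along some ray from each point. So $|\nabla\xi|=1$ a.e. Gradients converge weakly under locally uniform convergence of $1$-Lipschitz functions, so $\LC(a,\eps)$ gives $\bD\xi\le a\,m$. By the chain rule,
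\begin{equation}\label{eq-sub}
\bD e^{-a\xi}=a\,e^{-a\xi}\,(a\,m-\bD\xi)\ge0 .
\end{equation}
Define
\[
\cB=\{\xi+c:\ \xi\in\hat Y\setminus Y,\ \bD\xi=a\,m,\ c\in\RR\}.
\]
This set does not depend on $o$. It is $G$-invariant, and compact modulo constants.

Regard $\nu_s=Z_s^{-1}e^{-sr_o}m$ as a probability measure on $\hat Y$. Let $\nu$ be a weak limit along a sequence $s\downarrow a$, to which all limits in $s$ will refer. By \eqref{eq-Z}, $\nu(Y)=0$. The next argument is that of \cite[\S3]{LW}.

\begin{prop}\label{prop-PS}
The support of $\nu$ lies in $\cB$. Moreover, for every $y\in Y$,
\begin{equation}\label{eq-one}
\lim_{s\downarrow a}Z_s^{-1}\int e^{-sr_y}\,dm=1 .
\end{equation}
\end{prop}

\begin{proof}
The limit in \eqref{eq-one} equals $u(y)=\int e^{-a\xi(y)}\,d\nu(\xi)$. The function $u$ is locally Lipschitz. It is $G$-invariant because $m$ is, so it attains its maximum. It is subharmonic by \eqref{eq-sub}. Hence $u\equiv u(o)=1$.

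For every nonnegative compactly supported Lipschitz function $\psi$, the nonnegative quantity $\int\psi\,d\bD e^{-a\xi}$ therefore has $\nu$-integral zero. Using countably many $\psi$, we see that $\bD\xi=a\,m$ for $\nu$-almost every $\xi$. This is a closed condition on $\xi$.
\end{proof}

Let $E_x$ be the set of points $y\in A_x$ such that $b(x)-b(y)=d(x,y)$ for some $b\in\cB$. It is compact.

\begin{prop}\label{prop-positive}
If $\int_1^\infty\eps<\infty$, then $m(E_x)>0$ for every $x\in Y$.
\end{prop}

\begin{proof}
Carry out the construction above with $o=x$. Let $\mathcal U_j$ be the closed $1/j$-neighbourhood of $\supp\nu$ in $\hat Y$, and set
\[
W_j=\{y\in A_x:\ \xi(y)=-r_x(y)\text{ for some }\xi\in\mathcal U_j\}.
\]
These sets are compact and decrease with $j$. By compactness and Proposition \ref{prop-PS}, their intersection lies in $E_x$.

Lemma \ref{lem-shadow} applies to $B=\mathcal U_j\cap\{z\in Y:r_x(z)\ge2\}$ and $W=W_j$. Since $\nu_s(\mathcal U_j)\to1$ and $\nu_s(B(x,2))\to0$, we obtain from \eqref{eq-Z}
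\[
1=\lim_{s\downarrow a}\nu_s(B)\le\liminf_{s\downarrow a}\frac{I(\infty)\,m(W_j)}{(s-a)Z_s}\le\frac{I(\infty)}{c_0}\,m(W_j).
\]
Now let $j\to\infty$.
\end{proof}

\subsection{The Hessian of a Busemann function}
For $b\in\cB$ we have $|\nabla b|=1$ and $\Delta b=a$. So \eqref{eq-Bochner} and \eqref{eq-product} give
\begin{equation}\label{eq-Hess}
|\Hess b|_{HS}\le L,\qquad \Hess b(\nabla b,\cdot)=0 .
\end{equation}
By \eqref{eq-product}, for $b,b'\in\cB$ the function $\ip{\nabla b}{\nabla b'}$ has a $2L$-Lipschitz representative. We denote it by $g(b,b')$, and we put
\[
\Theta=2-2g(b,b')=|\nabla b'-\nabla b|^2 .
\]
Using \eqref{eq-product} and the second part of \eqref{eq-Hess} for both functions, we find
\begin{equation}\label{eq-angle}
|\ip{\nabla\Theta}{\nabla b'}|=2\,\big|\Hess b(\nabla b'-\nabla b,\nabla b'-\nabla b)\big|\le2L\,\Theta\quad\text{a.e.}
\end{equation}

\subsection{Regular Lagrangian Flow of $\nabla b$}
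Fix $x\in Y$ and a compactly supported $1$-Lipschitz function $\chi:Y\to[0,1]$ equal to $1$ on $B(x,10)$. For $b\in\cB$, Theorem \ref{thm-RLF} applies to $\chi\nabla b$ with $L'=L+1$. Call the flow $F^b_t$. For $y\in B(x,5)$, $|t|\le5$ and $b'\in\cB$,
\begin{equation}\label{eq-along}
b'(F_t^by)=b'(y)+\int_0^tg(b,b')(F^b_sy)\,ds .
\end{equation}

\begin{lem}\label{lem-flow}
Let $b,b'\in\cB$.
\begin{itemize}
\item[(i)] If $b(x)-b(y)=d(x,y)=t\le2$, then $y=F^b_{-t}x$.
\item[(ii)] For $|t|\le2$ we have $d(F^b_tx,F^{b'}_tx)\le C(L)\,\Theta(x)^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{eq-along}, $b$ increases at unit rate along $s\mapsto F^b_sx$ for $|s|\le5$. So this curve is a minimizing geodesic. Follow it backwards from $F^b_1x$ to $x$, and then follow a minimizing geodesic from $x$ to $y$. The function $b$ decreases at unit rate along the whole path, so the path is minimizing. Since geodesics do not branch, $y=F^b_{-t}x$.

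(ii) By \eqref{eq-angle} and Gronwall's lemma,
\begin{equation}\label{eq-Gronwall}
\Theta(F^{b'}_sy)\le e^{2L|s|}\,\Theta(y)
\end{equation}
for almost every $y$, and hence for every $y$ by continuity.

Let $\psi$ be $1$-Lipschitz with compact support, and let $0\le t\le2$. Negative times are treated in the same way. Composition with $F^b_\tau$ is a strongly continuous group on $L^2(m)$. Its generator acts on compactly supported Lipschitz functions by $f\mapsto\ip{\nabla f}{\chi\nabla b}$, and the same holds for $b'$. The function $\psi\circ F^b_\tau$ is compactly supported and $e^{L'|\tau|}$-Lipschitz. Hence $s\mapsto\psi\circ F^b_{t-s}\circ F^{b'}_s$ is a Lipschitz curve in $L^2(m)$, with derivative
\[
\big\langle\nabla(\psi\circ F^b_{t-s}),\,\chi(\nabla b'-\nabla b)\big\rangle\circ F^{b'}_s .
\]
Integrating in $s$ and using \eqref{eq-Gronwall}, we get
\[
|\psi(F^{b'}_ty)-\psi(F^b_ty)|\le e^{2L'}\int_0^t\Theta(F^{b'}_sy)^{1/2}\,ds\le C(L)\,\Theta(y)^{1/2}
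\]
for almost every $y$. Both ends of this inequality are continuous in $y$, so it holds at $x$. Take the supremum over $\psi$.
\end{proof}

\section{$Y$ is a smooth manifold}\label{sec-smooth}

In this section we also assume $\int_1^\infty\eps<\infty$. Let $n$ be the essential dimension of $Y$.

\subsection{Directions of the Busemann functions}
Fix any $x\in Y$. By continuity, the kernel $(b,b')\mapsto g(b,b')(x)$ on $\cB$ is positive semidefinite. So there is an inner product space $T_x$ spanned by unit vectors $v_b$, $b\in\cB$, with $\ip{v_b}{v_{b'}}=g(b,b')(x)$.

\begin{prop}\label{prop-span}
The space $T_x$ has dimension $n$, and no nonzero quadratic form on $T_x$ vanishes at all the vectors $v_b$.
\end{prop}

\begin{proof}
If $v_{b_1},\dots,v_{b_k}$ are independent, then $\det(g(b_i,b_j))>0$ on a neighbourhood of $x$. The tangent module has dimension $n$, so $k\le n$. Thus $\dim T_x\le n$.

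Let $\mathcal C=\{tv_b:1\le t\le2,\ b\in\cB\}\subset T_x$. Since $|v_b-v_{b'}|^2=\Theta(x)$, Lemma \ref{lem-flow}(ii) shows that
\[
tv_b\longmapsto F^b_{-t}x
\]
is a well defined Lipschitz map from $\mathcal C$ to $Y$. Its image contains $E_x$, by Lemma \ref{lem-flow}(i). Proposition \ref{prop-positive} and $m\ll\mathcal H^n$ give $\mathcal H^n(E_x)>0$. Hence $\mathcal H^n(\mathcal C)>0$. This forces $\dim T_x=n$, and it prevents $\mathcal C$ from lying in the zero set of a nonzero quadratic form.
\end{proof}

\subsection{Busemann coordinates}
Choose $b_1,\dots,b_n\in\cB$ such that $v_{b_1},\dots,v_{b_n}$ is a basis of $T_x$. Put $\bb=(b_1,\dots,b_n)$ and $g^{ij}=g(b_i,b_j)$. Near $x$ the matrix $(g^{ij})$ has a Lipschitz inverse $(g_{ij})$. We sum over repeated indices.

\begin{prop}\label{prop-chart}
The map $\bb$ is a bi-Lipschitz homeomorphism from a neighbourhood of $x$ onto an open set $\Omega\subset\RR^n$. In this chart, $d$ is locally the distance of the Riemannian metric $g_{ij}$, and $m=\rho\,\mathcal L^n$ with $\ln\rho$ locally Lipschitz. For Lipschitz functions $f,f'$,
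\begin{equation}\label{eq-chain}
\ip{\nabla f}{\nabla f'}=g^{ij}\,\partial_if\,\partial_jf'\quad\text{a.e.}
\end{equation}
\end{prop}

\begin{proof}
Let $u=(g^{ij}(x))^{-1/2}\,\bb$. We claim that
\begin{equation}\label{eq-ratio}
\frac{|u(y)-u(z)|}{d(y,z)}\longrightarrow1\qquad\text{as }y,z\to x,\ y\ne z .
\end{equation}
Take sequences $y_j,z_j\to x$. Rescale the distance and the map $u-u(y_j)$ by $d(y_j,z_j)^{-1}$, and normalize the measure. Along a subsequence, the rescaled spaces based at $y_j$ converge to a space $Z$ of essential dimension at most $n$. The Laplacians of the rescaled maps tend to zero, and their Gram matrices tend to the identity by continuity of $g^{ij}$. By Lemma \ref{lem-split}, $Z=\RR^n\times Z'$ and the maps converge to the projection. The dimension bound forces $Z'$ to be a point. This proves \eqref{eq-ratio}. In particular, $\bb$ is bi-Lipschitz near $x$.

For $y$ near $x$ and small $t\in\RR^n$, identity \eqref{eq-along} gives
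\[
\bb\big(F^{b_1}_{t_1}\circ\cdots\circ F^{b_n}_{t_n}(y)\big)=\bb(y)+(g^{ij}(y))\,t+O(|t|^2).
\]
The left side is continuous in $t$. By the Brouwer degree, $\bb$ is an open map near $x$.

The argument for \eqref{eq-ratio} applies at each point of the chart, with $g^{ij}$ evaluated there. So curves have the same length for $d$ and for $g_{ij}$. As $d$ is a length metric, the two distances agree locally.

Let $\mu$ be the image of $m$ in the chart, which we shrink to make $g_{ij}$ uniformly Lipschitz. The vector field $X_k=g_{ki}\nabla b_i$ has bounded divergence. For $\psi\in C^1_c(\Omega)$, the chain rule gives $\ip{\nabla(\psi\circ\bb)}{X_k}=(\partial_k\psi)\circ\bb$. Hence
\[
\Big|\int\partial_k\psi\,d\mu\Big|\le C\int|\psi|\,d\mu .
\]
The mollifications $\mu_\tau$ of $\mu$ therefore satisfy $|\partial_k\mu_\tau|\le C\mu_\tau$. Letting $\tau\to0$, we see that $\mu$ has a positive density $\rho$ with $\ln\rho$ locally Lipschitz. Finally, \eqref{eq-chain} is the chain rule for $C^1$ functions. It extends to Lipschitz functions by mollification, since the gradient is a closed operator.
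\end{proof}

\subsection{Smoothness of the metric}

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
Work in the chart of Proposition \ref{prop-chart}. For $b\in\cB$, identity \eqref{eq-chain} gives $\partial_ib=g_{ij}\,g(b,b_j)$, so $b$ is $C^{1,1}$. The equation $\bD b=a\,m$ reads $\partial_i(\rho g^{ij}\partial_jb)=a\rho$. Applied to the coordinate functions, it gives
\begin{equation}\label{eq-rho}
\partial_i(\rho g^{ij})=a\rho\qquad(1\le j\le n).
\end{equation}
Consequently every $b\in\cB$ satisfies
\begin{equation}\label{eq-system}
g^{ij}\partial_i\partial_jb+a\sum_j\partial_jb=a,\qquad g^{ij}\,\partial_ib\,\partial_jb=1 .
\end{equation}

By Proposition \ref{prop-span}, there are $f_1,\dots,f_p\in\cB$, with $p=n(n+1)/2$, such that the tensors $df_l\otimes df_l$ form a basis of the symmetric $2$-tensors at $x$. They remain a basis near $x$. There the second equation in \eqref{eq-system}, written for $f_1,\dots,f_p$, is an invertible linear system for $(g^{ij})$. So $g^{ij}$ is a smooth function of $df_1,\dots,df_p$.

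Suppose that $g^{ij}\in C^{k,1/2}_{loc}$, which is true for $k=0$. Schauder theory for the first equation in \eqref{eq-system} shows that all $b\in\cB$ lie in $C^{k+2,1/2}_{loc}$. Then $g^{ij}\in C^{k+1,1/2}_{loc}$. By induction, $g^{ij}$ and all $b\in\cB$ are smooth near $x$. Equation \eqref{eq-rho} expresses $d\ln\rho$ in terms of $g^{ij}$ and its derivatives, so $\rho$ is smooth too.

The point $x$ was arbitrary. The transition maps between these charts have components in $\cB$, so they are smooth. Thus $Y$ is a smooth Riemannian manifold and $m=e^{-\phi}\vol$. The function $\phi$ is $G$-invariant, hence bounded. Since $h(Y)>0$, the dimension is at least two.
\end{proof}

\section{The geodesic flow}\label{sec-flow}

In this section $Y$ is a smooth Riemannian $n$-manifold, $m=e^{-\phi}\vol$ with $\phi$ smooth, and
\begin{equation}\label{eq-threshold}
\liminf_{T\to\infty}I(T)/T=0 .
\end{equation}
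We do not assume that $\eps$ is integrable. As above, $\phi$ is bounded and $n\ge2$.

The set $\cB$ is nonempty by Proposition \ref{prop-PS}. By elliptic regularity it consists of smooth functions, and it is compact modulo constants in $C^\infty_{loc}$. Hence
\[
\Lambda=\{\nabla b(y):b\in\cB,\ y\in Y\}\subset SY
\]
is closed and $G$-invariant. The gradient curves of $b$ are lines, so $\Lambda$ is also invariant under the geodesic flow.

\subsection{Expansion along the flow}
Let $v=\nabla b(y)$, and let $\gamma$ be the line with $\dot\gamma(0)=v$. Let $U(v)$ and $U_T(v)$ be the restrictions to $v^\perp$ of the Hessians of $b$ and $r_{\gamma(-T)}$ at $y$. The latter function is smooth near $y$ because $\gamma$ is a line. The difference $r_{\gamma(-T)}-b$ has a minimum at $y$. Together with $\LC(a,\eps)$, this gives
\begin{equation}\label{eq-U}
U_T(v)\ge U(v),\qquad \tr\big(U_T(v)-U(v)\big)\le\eps(T),\qquad \tr U(v)=a+d\phi(v).
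\end{equation}
Thus $U$ is the uniform limit of $U_T$. It depends only on $v$, and it is continuous on $\Lambda$.

In a parallel frame along $\gamma$, let $P_v(t)$ solve $P_v'=U(\dot\gamma)P_v$ with $P_v(0)=\mathrm{Id}$. This Jacobi tensor is the differential of the gradient flow of $b$ along the level sets. Put
\[
M_v(t)=\int_0^tP_v(s)^{-1}P_v(s)^{-\top}\,ds .
\]
The Jacobi tensor with initial value $0$ and initial derivative $\mathrm{Id}$ is $A_v=P_vM_v$.

\begin{prop}\label{prop-expand}
There are $C,\lambda>0$ such that $\|P_v(t)^{-1}\|\le Ce^{-\lambda t}$ for all $v\in\Lambda$ and $t\ge0$.
\end{prop}

\begin{proof}
We have $A_v'A_v^{-1}=U_t(\dot\gamma(t))$. By \eqref{eq-U},
\[
(\ln\det M_v)'(t)=\tr\big(U_t(\dot\gamma(t))-U(\dot\gamma(t))\big)\le\eps(t).
\]
Since $\|U\|\le L$, the eigenvalues of $M_v(1)$ lie between two positive constants independent of $v$. Also $M_v(T)\ge M_v(1)$ for $T\ge1$. It follows that
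\[
\|M_v(T)\|\le C\det M_v(T)\le C'I(T).
\]
By \eqref{eq-threshold} we can fix $T$ such that $\|M_v(T)\|\le T/8$ for all $v\in\Lambda$. Then, for $w\in v^\perp$,
\[
\int_{T/2}^T|P_v(s)^{-\top}w|^2\,ds\le\frac T8\,|w|^2 .
\]
So $|P_v(s)^{-\top}w|\le|w|/2$ for some $s\in[T/2,T]$. Repeat the argument with $\dot\gamma(s)$ and $P_v(s)^{-\top}w$ in place of $v$ and $w$, and continue. The norm halves at each step, and between steps it grows by a factor at most $e^{LT}$.
\end{proof}

In particular $M_v(t)$ converges uniformly to a positive definite limit $\bar M_v$, which is continuous and $G$-invariant on $\Lambda$. Consider the Jacobi tensor
\begin{equation}\label{eq-stable}
Q_v(t)=P_v(t)\big(\bar M_v-M_v(t)\big)\bar M_v^{-1}=\bar M_{\dot\gamma(t)}\,P_v(t)^{-\top}\bar M_v^{-1}.
\end{equation}
It decays exponentially as $t\to\infty$. It satisfies $Q_v'=S(\dot\gamma)Q_v$, where $S(v)=U(v)-\bar M_v^{-1}$. The graphs of $U$ and $S$ are therefore transverse invariant bundles. The geodesic flow uniformly expands the first and uniformly contracts the second. In other words, $\Lambda$ is a hyperbolic set.

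\subsection{The flow is Anosov}
For the rest of this section, $G$ acts freely and discretely, so that $X=Y/G$ is a closed manifold.

\begin{prop}\label{prop-all}
We have $\Lambda=SY$. Thus every geodesic of $Y$ is a line, and the geodesic flow of $X$ is Anosov.
\end{prop}

\begin{proof}
Regard $\Lambda$ as a compact hyperbolic subset of $SX$, and let $v=\nabla b(y)$. The vectors $\nabla b(y')$, for $y'$ near $y$, form a smooth $n$-disc contained in $\Lambda$. Its tangent space is spanned by the flow direction and the graph of $U$, so it is transverse to the stable bundle. The local stable manifolds of its points are $(n-1)$-discs that vary continuously in the $C^1$ topology. Their union therefore contains a neighbourhood $O$ of $v$ in $SX$.

The forward orbit of any vector in $O$ converges to $\Lambda$. So every recurrent vector in $O$ belongs to $\Lambda$. The flow preserves the finite Liouville measure, so recurrent vectors are dense. As $\Lambda$ is closed, $O\subset\Lambda$. Thus $\Lambda$ is open and closed in the connected manifold $SX$.
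\end{proof}

\subsection{The weight is constant}

\begin{prop}\label{prop-weight}
The function $\phi$ is constant, and every horosphere of $Y$ has mean curvature $a$.
\end{prop}

\begin{proof}
The flip $v\mapsto-v$ exchanges the stable and unstable bundles, so $S(v)=-U(-v)$. By \eqref{eq-U}, $\tr S(v)=-a+d\phi(v)$. Writing $\delta(t)=\phi(\gamma(t))-\phi(\gamma(0))$, we get
\[
\det P_v(t)=e^{at+\delta(t)},\qquad \det Q_v(t)=e^{-at+\delta(t)}.
\]
Taking determinants in \eqref{eq-stable} shows that $e^{-2\phi}\det\bar M$ is invariant under the flow. A volume preserving Anosov flow is ergodic. So this continuous function equals a constant $c>0$.

The exponential map at any point $y$ is a diffeomorphism, by Proposition \ref{prop-all}. The weighted area of the sphere of radius $t$ about $y$ is therefore
\[
\int_{S_yY}e^{-\phi(\gamma_v(t))}\det A_v(t)\,dv
=e^{at-\phi(y)}\int_{S_yY}\det M_v(t)\,dv
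=\big(c\,|S^{n-1}|\,e^{\phi(y)}+o(1)\big)\,e^{at}.
\]
Hence the limit in \eqref{eq-one} equals $e^{\phi(y)-\phi(o)}$. By Proposition \ref{prop-PS}, $\phi$ is constant. Now $\tr U=a$ on all of $SY$, by \eqref{eq-U}.
\end{proof}

\section{Proofs of Theorems \ref{thm-MCP}, \ref{thm-LC} and \ref{thm-stab}}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-LC}]
The inequality is Lemma \ref{lem-shadow}. Suppose that $h(Y)=a$. In case (i), Theorem \ref{thm-smooth} shows that $Y$ is smooth, and \eqref{eq-threshold} holds because $I$ is bounded. So in both cases Section \ref{sec-flow} applies, with $G$ the deck group.

By Propositions \ref{prop-all} and \ref{prop-weight}, $Y$ is simply connected, $m$ is a multiple of the volume, and $X$ satisfies the hypotheses of Theorem \ref{thm-AH}. Therefore $Y$ is a rank one symmetric space. (For $n=2$ this is immediate, since $U=a$ and the Riccati equation gives curvature $-a^2$.) The converse is clear.
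\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-MCP}]
The hypothesis implies $\LC(a,\eps)$ with $a=N-1$ and $\eps(r)=a(\coth r-1)$. This function is integrable at infinity, so Theorem \ref{thm-LC} applies.

It remains to decide which rank one symmetric spaces of entropy $a=(n-1+q)\kappa$ satisfy $\Delta r\le a\coth r$. If $\kappa\ge1$, then \eqref{eq-model} gives $\Delta r\le a\coth\kappa r\le a\coth r$. If $\kappa<1$ the inequality fails for large $r$, because
\[
\Delta r-a\sim2\kappa(n-1-q)\,e^{-2\kappa r},\qquad a\coth r-a\sim2a\,e^{-2r},
\]
and $q<n-1$. The condition $\kappa\ge1$ is the same as $n+q\le N$. Finally, every rank one symmetric space has a compact quotient.
\end{proof}

\begin{rmk}\label{rmk-recover}
Suppose that $X$ is an $\RCD^*(-(N-1),N)$ space with $h(X)=N-1$. Its universal cover satisfies $\MCP(-(N-1),N)$, so it is one of the spaces above. Its Ricci curvature $-(n-1+3q)\kappa^2$ is at least $-(N-1)=-(n-1+q)\kappa$. Since $\kappa\ge1$, this forces $q=0$, $\kappa=1$ and $n=N$. This recovers \cite[Theorem 1.1]{CDNPSW}.
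\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
Suppose that $M_i$ satisfy the hypotheses with $\eta=1/i$ but not the conclusion. Put $\Gamma_i=\pi_1(M_i)$. Choose $o_i\in\tilde M_i$ and $\gamma_i\in\Gamma_i\setminus\{1\}$ such that $d(\gamma_io_i,o_i)$ is the systole. Normalize the measures so that $B(o_i,1)$ has mass one.

Along a subsequence, $(\tilde M_i,o_i,\Gamma_i)$ converges in the equivariant measured Gromov--Hausdorff sense to $(Y,o,G)$. The limit is an $\RCD(K,n)$ space satisfying $\MCP(-(N-1),N)$. The group $G$ is cocompact and preserves the measure. By Lemma \ref{lem-Fekete} and the Bishop--Gromov inequality, for each $R$,
\[
\limsup_i h(M_i)\le\frac1R\ln\big(C(n,K,D)\,m(B(o,R+D+4))\big).
\]
Letting $R\to\infty$ gives $h(Y)\ge N-1$, so equality holds. By Theorem \ref{thm-smooth}, $Y$ is a smooth manifold, of some dimension $k\le n$.

\emph{Step 1: $k=n$.} Under the volume assumption this follows from \cite{CC}. Otherwise take $b\in\cB$. By \eqref{eq-Hess},
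\[
N-1+d\phi(\nabla b)=\tr\Hess b\le\sqrt{-K(k-1)} .
\]
Average this along a gradient line. Since $\phi$ is bounded, $(N-1)^2\le-K(k-1)$. Hence $k>n-1$.

\emph{Step 2: $Y$ is Gromov hyperbolic and uniformly contractible.} Let $F_t$ be the gradient flow of $b$. By Proposition \ref{prop-expand}, $F_{-t}$ contracts vectors tangent to the level sets of $b$ by a factor $Ce^{-\lambda t}$.

Push a loop of length $\ell$ along the flow to the level $\{b=-t\}$. The annulus swept out has area at most $C\ell/\lambda$, and the length of the final loop tends to zero as $t\to\infty$. So $Y$ satisfies a linear isoperimetric inequality. It has bounded geometry, so it is Gromov hyperbolic \cite[III.H.2]{BH}.

The same deformation moves any ball $B(y,R)$ into a convex ball, in a time depending only on $R$. Hence $B(y,R)$ is contractible in $B(y,\varrho(R))$, for a function $\varrho$ independent of $y$.

\emph{Step 3: for large $i$, the group $\Gamma_i$ is torsion free and hyperbolic.} Fix $R$. For large $i$, every $R$-ball of $\tilde M_i$ is Gromov--Hausdorff close to a ball of $Y$. Since $\tilde M_i$ is simply connected, the local-to-global theorem \cite[Theorem A.1]{Co} shows that it is $\delta_0$-hyperbolic, with $\delta_0$ independent of $i$.

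By Step 1 and the Reifenberg theorem (\cite[Appendix 1]{CC}, \cite[Theorem 3.3]{KM}), the approximations can be taken to be homeomorphisms onto open sets. So, for fixed $R$ and large $i$, every $R$-ball of $\tilde M_i$ is contractible in the concentric ball of radius $\varrho(R+1)+1$.

Now take a map $S^j\to\tilde M_i$ with $j\le n$, and a fine triangulation of $S^j$. The vertices define a simplicial map to a Rips complex of $\tilde M_i$. This complex is contractible at a scale depending only on $\delta_0$ \cite[III.$\Gamma$.3]{BH}. So the vertex map extends to a triangulated ball, with simplices of controlled diameter. Extend the original map over these simplices by induction on their dimension. This uses the contractibility of balls at no more than $n+1$ radii, all independent of $i$. Thus $\tilde M_i$ is contractible for large $i$, and $\Gamma_i$ is torsion free.

\emph{Step 4: the systoles are bounded below.} Otherwise a subsequence of $\gamma_i$ converges to an isometry $\gamma_\infty$ fixing $o$. Let $\mu>0$ be the Margulis constant of \cite{KW}: the elements of $\Gamma_i$ that move $o_i$ by less than $\mu$ generate a virtually nilpotent group. The stabilizer of $o$ is compact. So some power $\gamma_\infty^p$, $p\ge1$, moves every point of $B(o,4D)$ by less than $\mu/2$. By Step 3, $\alpha_i=\gamma_i^p$ has infinite order.

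The group $\Gamma_i$ is generated by elements $\sigma$ with $d(\sigma o_i,o_i)\le3D$. For large $i$ and any such $\sigma$, both $\alpha_i$ and $\sigma^{-1}\alpha_i\sigma$ move $o_i$ by less than $\mu$. They generate a virtually nilpotent subgroup, which is cyclic by Step 3. So $\sigma$ preserves the pair of fixed points of $\alpha_i$ at infinity. Then $\Gamma_i$ is virtually cyclic, contradicting $h(M_i)>0$.

By Step 4, $G$ acts freely and discretely. By Theorem \ref{thm-MCP}, $Y$ is one of the listed symmetric spaces. The manifolds $M_i$ converge to the closed $n$-manifold $Y/G$. They are therefore diffeomorphic to it for large $i$, by \cite[Theorem A.1.12]{CC}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Kahler}]
By the comparison theorem of Li and Wang \cite{LiW}, the universal cover satisfies
\[
\Delta r\le2(k-1)\coth r+2\coth2r\le2k\coth r .
\]
Also $\Ric\ge-2(k+1)$. Take $n=2k$, $N=2k+1$ and $K=-2(k+1)$. Then $(N-1)^2=4k^2>4k^2-4=-K(n-2)$, so Theorem \ref{thm-stab} applies.

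The resulting symmetric space has $n+q\le N$, that is, $q\le1$. A closed K\"ahler manifold is not homotopy equivalent to a real hyperbolic manifold of dimension greater than two \cite{CT}. So $q=1$. Siu's rigidity theorem \cite{Siu} gives the biholomorphism, after conjugating the complex structure of the model if necessary.
\end{proof}

\end{document}
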